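# Stable symplectic classification of algebraic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the canonical symplectic structure of a high-degree cyclic cover of a simply connected projective surface depends only on numerical invariants, provided the polarization is primitive and sufficiently ample. The same theorem gives a stable form of the Sullivan conjecture in complex dimension two. In particular, there are arbitrarily many complete intersection surfaces of distinct multidegrees that are diffeomorphic, and indeed symplectomorphic. We also prove that the diffeomorphic abc-surfaces of Catanese and Wajnryb are symplectomorphic, answering a question of Catanese.

## 1. Introduction

A smooth projective surface with ample canonical class $K$ has a *canonical symplectic structure*, given by any symplectic form in the class $K$ that tames the complex structure. By Moser's theorem it is unique up to isotopy and invariant under deformation [Ca]. Below, "symplectomorphic" refers to these structures.

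Lee [Le] degenerated bidouble covers to show that certain symplectic manifolds of Gompf [Go] are complex surfaces. We use degenerations of branched covers to study the corresponding uniqueness problem: when do different algebraic surfaces define the same smooth or symplectic 4-manifold?

### Previous results

* Manetti [Ma] found diffeomorphic surfaces that are not deformation equivalent, and Catanese [Ca] showed that they are symplectomorphic. They are not simply connected.
* Catanese and Wajnryb [CW] found arbitrarily many deformation types on one simply connected smooth manifold. Whether these *abc-surfaces* are symplectomorphic is asked in [BCP, Question 8] and [CLW].
* Akhmedov–Katzarkov [AK] and Akhmedov–Auroux–Katzarkov [AAK] recently proved that the two deformation types of Horikawa surfaces with $K^2=16m$ are diffeomorphic and symplectomorphic.
* The Sullivan conjecture predicts that an $n$-dimensional complete intersection is determined up to diffeomorphism by its total degree, Pontryagin classes and Euler characteristic. It holds for $n=3$ (Wall, Jupp), $n=4$ [CN] and $n=5,6$ [Sh]. Kreck and Traving proved it for all $n\ge3$ when the total degree is sufficiently divisible [Kr]. For $n=2$ these methods do not apply, and homeomorphic complete intersections need not be diffeomorphic [Eb]. To my knowledge, no two complete intersection surfaces of general type with distinct multidegrees were known to be diffeomorphic.

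### New results

Let $S$ be a simply connected smooth projective surface, $L$ a very ample line bundle, and $\Sigma\in|L|$ a smooth curve of genus $g\geq 2$. Let $r$ be the divisibility of $K+L$. The root $(K+L)/r$ is an $r$-spin structure on $\Sigma$, so it gives each oriented simple closed curve a winding number in $\mathbb Z/r$.

Call $(S,L)$ **good** if $L$ is primitive, $g\ge10$, and the vanishing cycles of $|L|$ are exactly the nonseparating curves of winding number zero.

Banerjee and Salter proved the last condition for complete intersections [BS1]. They also proved it for every $S$ when $L$ is the product of a 6-jet ample and a very ample bundle [BS2]. In that case $g\ge10$, since some member has an ordinary 6-fold point, whose Milnor fibre has genus 10. Thus **$(S,L)$ is good whenever $L$ is primitive and is a product of seven very ample bundles.**

The **numerical type** of $(S,L)$ consists of the numbers $L^2$, $K\cdot L$, $K^2$, $c_2$ and the subgroup
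$$\Lambda=\{(L\cdot h,\ K\cdot h):h\in H_2(S;\mathbb Z)\}\subset\mathbb Z^2 .$$
It depends only on the lattice $H^2(S;\mathbb Z)$ with its two classes $K,L$.

A *multidegree* is an unordered tuple $\mathbf e=(e_1,\dots,e_j)$ of integers $\ge2$, of any length. Let $w_1,\dots,w_j$ be the fibre coordinates on the total space of $L^{\oplus j}$. Let $S(\mathbf e)$ be a surface in this total space cut out transversally by forms $Q_1,\dots,Q_j$ of degrees $e_1,\dots,e_j$ in the $w_i$ and the sections of $L$. We require that the parts of the $Q_i$ involving only $w$ have no common zero except $w=0$.

These surfaces form a connected family. The projection $p:S(\mathbf e)\to S$ is finite of degree $\prod e_i$, and
$$K_{S(\mathbf e)}=p^*(K+|\mathbf e|L),\qquad |\mathbf e|=\textstyle\sum(e_i-1).$$
For $\mathbf e=(m)$ one may take the $m$-fold cyclic cover branched along a smooth curve in $|mL|$.

**Theorem A.** *Let $(S,L)$ and $(S',L')$ be good pairs of the same numerical type. Then $S(\mathbf e)$ and $S'(\mathbf e)$ are symplectomorphic for all but finitely many multidegrees $\mathbf e$.*

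The surfaces $S$ and $S'$ need not be diffeomorphic; see Section 6. Write $X(\mathbf d)$ for a smooth complete intersection surface of multidegree $\mathbf d$.

**Theorem B (stable Sullivan conjecture for surfaces).** *Suppose $X(\mathbf d)$ and $X(\mathbf d')$ have the same total degree, Pontryagin class and Euler characteristic. Then $X(\mathbf d,\mathbf e)$ and $X(\mathbf d',\mathbf e)$ are symplectomorphic for all but finitely many $\mathbf e$. In particular, for every $N$ there are $N$ mutually symplectomorphic complete intersection surfaces of general type with distinct multidegrees.*

Let $S_{a,b,c}$ be a smooth bidouble cover $z^2=f,\ w^2=h$ of $\mathbb P^1\times\mathbb P^1$, where $f$ and $h$ have bidegrees $(2a,2b)$ and $(2c,2b)$.

**Theorem C.** *For $a,b,c\ge2$, the symplectomorphism type of $S_{a,b,c}$ depends only on $b$ and $a+c$. Consequently, for every $N$ there are $N$ simply connected surfaces of general type that are symplectomorphic but pairwise not deformation equivalent.*

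The exceptional finite sets in Theorems A and B are not made explicit, and the unstabilized Sullivan conjecture for surfaces is not settled here.

To prove Theorem A, we determine the monodromy group of a Lefschetz pencil with its base points retained (Sections 3 and 4). The second homology of this group is small enough that high powers of the monodromy factorization depend only on the numerical type. A degeneration of $S(\mathbf e)$ turns this into a symplectomorphism (Section 5). The proof of Theorem C is separate (Section 7).

## 2. Tools

Let $P$ be a compact oriented surface with nonempty boundary, and $\mathrm{Mod}(P)$ its mapping class group rel boundary. A *framing* $\xi$ is a nowhere zero vector field, up to homotopy rel boundary. Write $\xi(a)$ for the winding number of an oriented simple closed curve $a$, and $T_a$ for the Dehn twist. We use the following results of Calderon and Salter [CS, Theorem B and §§2, 5], for genus at least 5.

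* **(F1)** The stabilizer of $\xi$ is generated by the twists about nonseparating curves with $\xi(a)=0$.
* **(F2)** Suppose $\partial P$ is connected and $P$ is a regular neighbourhood of such curves, pairwise meeting at most once, whose intersection graph is a tree containing $E_6$. Then the twists about these curves generate the stabilizer.
* **(F3)** The stabilizer is transitive on oriented nonseparating curves of any given winding number. Any two integers are the winding numbers of two curves meeting once.

For $\rho\ge0$, let $G_\rho\subset\mathrm{Mod}(P)$ be the stabilizer of the $\rho$-spin structure rel boundary obtained by reducing $\xi$ mod $\rho$. We also use a theorem of Randal-Williams [RW, §§1.1–1.2, 2.2].

* **(F4)** In genus at least 10, $H_2(G_\rho)\cong H_2(\Omega_0^\infty \mathbf M_\rho)$. Here $\mathbf M_0=\mathbf S^{-2}$, and for $\rho\ge2$, $\mathbf M_\rho$ is the Thom spectrum of $-\mathcal O(\rho)$ over $\mathbb{CP}^\infty$.

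For $\rho=1$, Harer's theorem gives $H_2(G_1)=\mathbb Z$.

The next observation will remove any need to compute periods.

**Lemma 2.1.** *Let $\omega_0,\omega_1$ be symplectic forms on a closed manifold, with $[\omega_i]=-c_1(\omega_i)$. If all the forms $(1-\tau)\omega_0+\tau\omega_1$, $0\le\tau\le1$, are nondegenerate, then $\omega_0$ and $\omega_1$ are symplectomorphic.*

*Proof.* Nondegeneracy gives $c_1(\omega_0)=c_1(\omega_1)$. So the path has constant cohomology class, and Moser's theorem applies. ∎

## 3. Vanishing cycles relative to the base points

Let $(S,L)$ be good, and put $d=L^2$; note that $d\ge3$. As $L$ is primitive, $\Lambda$ is generated by $(1,k)$ and $(0,\rho)$, for unique $\rho\ge0$ and $k\in\mathbb Z/\rho$. Thus $r=\gcd(k+1,\rho)$.

Take a general Lefschetz pencil $\langle s_0,s_1\rangle$, with $\Sigma=\{s_0=0\}$ and base locus $B$. Let $P$ be $\Sigma$ minus small discs around the $d$ points of $B$.

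Let $V$ be the set of isotopy classes in $P$ of vanishing cycles of the pencil, along all paths and with both orientations. The monodromy group $G=\langle T_v:v\in V\rangle\subset \mathrm{Mod}(P)$ preserves $V$. By Zariski's theorem, the curves in $V$ give all vanishing cycles of $|L|$ in the closed surface $\Sigma$.

The braid group $\mathrm{Br}$ of $d$ points in $\Sigma$ acts on curves in $P$. Summing the strands gives a surjection $\mathrm{Br}\to H_1(\Sigma)$, $\beta\mapsto[\beta]$. Its kernel $\mathrm{SBr}$ is the *simple braid group*.

The next lemma is a variant of results of Dolgachev–Libgober, Shimada, Qiu–Zhou and Banerjee–Salter; see [BS1].

**Lemma 3.1.** *$V$ is invariant under $\mathrm{SBr}$.*

*Proof.* Fix $s_0$ and vary $s_1$ among sections transverse to $\Sigma$. Those giving Lefschetz pencils form a dense Zariski open set, so every loop can be moved into this set. Transport along such a loop preserves $V$.

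A general line of sections defines a simply branched cover $\Sigma\to\mathbb P^1$ with fibre $B$. It suffices to show that its braid monodromy group $H\subset\mathrm{Br}$ contains $\mathrm{SBr}$.

Disjoint paths to the branch values lift to arcs joining distinct points of $B$, and the half twists in these arcs generate $H$. The arcs form a connected graph whose complement is a union of discs. Thicken a spanning tree to a disc $\Delta$, and the remaining edges $\alpha_i$ to bands. The half twists in the tree generate the braid group $\mathrm{Br}_\Delta$ of $\Delta$.

Any arc between distinct points of $B$ that runs once over the $i$th band, and otherwise stays in $\Delta$, is $\mathrm{Br}_\Delta$-equivalent to $\alpha_i$. So its half twist lies in $H$.

The group $\mathrm{Br}$ is generated by $\mathrm{Br}_\Delta$ and one point push $\delta_i$ over each band. Choose $\delta_i$ to push the end point of a chain of arcs through all of $B$ in $\Delta$, along a simple loop otherwise disjoint from the chain. Then $\delta=\delta_i^{\pm1}$ fixes every arc of the chain but the first, and takes the first to an arc running once over the band. Hence $\delta\,\mathrm{Br}_\Delta\,\delta^{-1}\subset H$.

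Given $\alpha_l$, push a point that is not one of its ends once over the $i$th band, in the direction of $\delta$, along a loop missing $\alpha_l$. This is possible because $d\ge3$ and $\Delta\setminus\alpha_l$ is connected. The push lies in $\mathrm{Br}_\Delta\,\delta\,\mathrm{Br}_\Delta\subset H\delta$ and commutes with the half twist in $\alpha_l$. So $\delta$ conjugates this half twist into $H$.

Thus $H$ is normal and contains a half twist. The normal closure of a half twist is $\mathrm{SBr}$. ∎

Let $UTP$ be the unit tangent bundle, $z\in H_1(UTP)$ the fibre class, and $\tilde a$ the class of the tangent lift of a curve $a$.

**Proposition 3.2.** *There is a homomorphism $\phi:H_1(UTP)\to\mathbb Z/\rho$ with $\phi(z)=1$ such that $V$ consists exactly of the nonseparating curves with $\phi(\tilde a)=0$. Up to orientation-preserving diffeomorphism, $(P,V)$ depends only on the numerical type.*

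*Proof.* **Step 1: the homomorphism.** Put $C_\infty=\{s_1=0\}$ and $U=S\setminus C_\infty$. Up to homotopy, $U$ is $P$ with thimbles attached. The function $s_0/s_1$ identifies $K^{-1}|_P$ with $TP$. The tangent field of a vanishing cycle then extends to a nonzero section of $K^{-1}$ over its thimble. Therefore $H_1(UTP)/\langle\tilde v:v\in V\rangle$ is the first homology of the circle bundle of $K^{-1}$ over $U$.

Since $L$ is primitive, $H_1(U)=0$. In particular $V$ spans $H_1(P)$. The image of $H_2(U)$ in $H_2(S)$ is $L^\perp$, so the Gysin sequence gives
$$H_1(UTP)/\langle\tilde v:v\in V\rangle\cong\mathbb Z/\rho,\qquad z\mapsto1. \tag{1}$$
This defines $\phi$.

Let $\varepsilon_i\in H_1(UTP)$ be the loop around the $i$th base point, lifted by a vector field that extends without zeros over the deleted disc. Then $\sum\varepsilon_i=(2g-2)z$. We claim that
$$\phi(\varepsilon_i)=k+1. \tag{2}$$
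Take coordinates at the base point with $s_0/s_1=x/y$. Then $\varepsilon_i$ is a meridian of $C_\infty$, lifted by the section $y\,\partial_y\wedge\partial_x$ of $K^{-1}$.

Represent a class $h$ with $L\cdot h=1$ by a surface that meets $C_\infty$ only at this base point and agrees with $\Sigma$ near it. Counting zeros of a section of $K^{-1}$ on this surface shows that the meridian lifted by $\partial_y\wedge\partial_x$ has value $K\cdot h=k$. The factor $y$ adds $1$, proving (2).

**Step 2: offsets.** Let $a\subset P$ be nonseparating. The curves in $P$ isotopic to $a$ in $\Sigma$ are the curves $\beta(a)$ with $\beta\in\mathrm{Br}$. Point pushes along loops disjoint from $a$ fix $a$, and they realize every class in $a^\perp\subset H_1(\Sigma)$. Hence the $\mathrm{SBr}$-orbit of $\beta(a)$ depends only on the *offset* $\langle[\beta],a\rangle\in\mathbb Z$.

**Step 3: a standard configuration.** Consider the two trees with one trivalent vertex and arms of lengths $(1,2,2g-4)$ and $(3,2,2g-6)$. Each has $2g$ vertices, contains $E_6$, and has a perfect matching. Plumbing annuli along either tree therefore gives a surface of genus $g$ with one boundary component. Fix one such model for each tree.

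The quadratic form equal to $1$ on all core curves has Arf invariant $1+\binom{g-2}2$ for the first tree and $\binom{g-2}2$ for the second. This is computed by splitting off the centre together with the odd arm, which leaves two even chains.

Up to diffeomorphism, $\Sigma$ has one $r$-spin structure if $r$ is odd, and two, distinguished by the Arf invariant, if $r$ is even [RW, §2.4]. As $(S,L)$ is good, one of the two models is realized by curves $a_1,\dots,a_{2g}$ that are vanishing cycles in $\Sigma$.

The model can be chosen from the numerical type alone. For odd $r$, take the first. For even $r$, the surface $\Sigma$ is characteristic and its Rokhlin form equals $1$ on vanishing cycles. So the Arf invariant is $(\mathrm{sign}(S)-L^2)/8$ mod $2$ by [FK].

Move the configuration off $B$. The $a_i$ are a basis of $H_1(\Sigma)$, so a single braid can realize any prescribed $2g$ offsets. By Step 2 and Lemma 3.1, we may therefore assume that all $a_i\in V$.

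Let $\Sigma_1\subset P$ be their regular neighbourhood. Its complement in $\Sigma$ is a disc containing $B$. Let $\xi_1$ be a framing of $\Sigma_1$ with $\xi_1(a_i)=0$ for all $i$. By (F2), $G$ contains the stabilizer of $\xi_1$.

**Step 4: an invariant that decides membership in $V$.** Put
$$A=H_1(UTP)/\langle\tilde a_i,\ \varepsilon_i-\varepsilon_l\rangle=\langle z,\varepsilon\mid d\varepsilon=(2g-2)z\rangle,$$
and let $\nu(a)\in A$ be the class of $\tilde a$. For $a\subset\Sigma_1$ we have $\nu(a)=\xi_1(a)z$. Sliding a curve across a base point changes its lift by $\pm\varepsilon_i$. So, with the appropriate sign convention for the pairing,
$$\nu(\beta a)=\nu(a)+\langle[\beta],a\rangle\,\varepsilon. \tag{3}$$

We claim that if $a\in V$, and $b$ is nonseparating with $\nu(b)=\nu(a)$, then $b\in V$.

Write $a=\beta(a')$ and $b=\beta'(b')$ with $a',b'\subset\Sigma_1$, and let $n,n'$ be the offsets. Then
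$$\xi_1(a')z+n\varepsilon=\xi_1(b')z+n'\varepsilon,$$
so $d$ divides $n-n'$. Sliding $b'$ across the whole disc $\Sigma\setminus\Sigma_1$ changes $n'$ by $\pm d$. We may thus assume $n=n'$. Then $\xi_1(a')=\xi_1(b')$, because $z$ has infinite order in $A$.

By (F3), some $\gamma\in G$ takes $a'$ to $b'$. The curve $\gamma(a)=(\gamma\beta\gamma^{-1})(b')$ lies in $V$ and has offset $n$. By Step 2 it is $\mathrm{SBr}$-equivalent to $b$. This proves the claim.

**Step 5: $\nu(V)$ is a subgroup of $A$.** By (F3) and (3), any two elements of $A$ are the values of $\nu$ on two curves $a,b$ meeting once. If both elements lie in $\nu(V)$, then $a,b\in V$ by Step 4. The curves $T_a^{\pm1}(b)$ then lie in $V$ and have the values $\nu(b)\pm\nu(a)$.

By (1) and (2), $A/\nu(V)=\mathbb Z/\rho$. Together with Step 4, this proves the description of $V$.

Finally, $\phi$ is determined by $\phi(z)=1$, $\phi(\tilde a_i)=0$ and $\phi(\varepsilon_i)=k+1$. These values and the model configuration depend only on the numerical type. ∎

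## 4. Powers of the monodromy factorization

Lift $\phi$ to a homomorphism $H_1(UTP)\to\mathbb Z$ with $z\mapsto 1$, and represent the lift by a framing $\xi$. Thus $V$ is the set of nonseparating curves with $\xi(a)\equiv0\pmod\rho$.

**Lemma 4.1.** *$G=G_\rho$, and the twists $T_v$, $v\in V$, form one conjugacy class of $G$.*

*Proof.* For $\rho=0$ this is (F1) and (F3). Let $\rho>0$.

The framings with the boundary values of $\xi$ form a torsor under $H=H^1(P,\partial P)=H_1(P)$. Twists act by
$$T_a\eta=\eta\pm\eta(a)[a].$$
So $G\subset G_\rho=\{\gamma:\gamma\xi\in\xi+\rho H\}$. By (F1), $G$ contains the stabilizer of $\xi$. It remains to show $G\xi=G_\rho\xi$.

Band-summing a nonseparating curve with the boundary of a disjoint one-holed torus changes its winding number by $\pm2$, the sign depending on the side used. Thus the winding number can be changed by any even integer without changing the homology class. Let $\eta\in\xi+\rho H$, and recall that $V$ spans $H$.

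If $\rho$ is even, each $v\in V$ is homologous to some $a\in V$ with $\eta(a)=\rho$. Hence $\eta\pm\rho[v]\in G\eta$, and $G$ is transitive on $\xi+\rho H$.

If $\rho$ is odd, we can arrange $\eta(a)\in\{\rho,2\rho\}$. This gives $G\eta\supset\eta+2\rho H$. Also, every nonseparating $a$ is homologous to some $a'\in V$ with $\eta(a')\equiv\eta(a)\pmod 2$, and then $T_{a'}\eta\equiv T_a\eta\pmod{2H}$.

Nonseparating twists generate $\mathrm{Mod}(P)$. So for each $\gamma\in G_\rho$ there is $\gamma'\in G$ with $\gamma'\xi\equiv\gamma\xi\pmod{2H}$. The difference lies in $2H\cap\rho H=2\rho H$, whence $\gamma\xi\in G\xi$.

For conjugacy, let $v\in V$, and choose $c$ meeting $v$ once with $\xi(c)=\rho$. A power of $T_c\in G$ takes $v$ to a curve of winding number $0$. Now apply (F3). ∎

**Lemma 4.2.** *$H_2(G)$ is zero if $\rho=0$, and cyclic if $\rho>0$.*

*Proof.* We may assume $\rho\neq1$. For a space with cyclic fundamental group, Hopf's exact sequence shows that $\pi_2$ surjects onto $H_2$. So by (F4) it suffices to examine $\pi_1\mathbf M_\rho$ and $\pi_2\mathbf M_\rho$. For $\rho=0$ these are $\pi_3^s=\mathbb Z/24$ and $\pi_4^s=0$.

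For $\rho\ge2$, the double suspension of $\mathbf M_\rho$ has one cell in each dimension $0,2,4,\dots$. Consider its Atiyah–Hirzebruch spectral sequence. The nonzero terms of total degree 3 are $E_{0,3}=\mathbb Z/24$ and $E_{2,1}=\mathbb Z/2$. Those of total degree 4 are $E_{2,2}=\mathbb Z/2$ and $E_{4,0}=\mathbb Z$.

If $u$ is the Thom class and $x$ generates $H^2(\mathbb{CP}^\infty)$, then
$$Sq^2u=\rho\,xu,\qquad Sq^2(xu)=(1+\rho)\,x^2u.$$

For odd $\rho$, the 2-cell is attached by the Hopf map $\eta$. Since $\eta^2\ne0$ and $\eta^3\neq0$, the differential $d_2$ is injective on $E_{2,1}$ and $E_{2,2}$. For even $\rho$, the 4-cell is attached to the 2-cell by $\eta$, and $d_2$ maps onto $E_{2,1}$ and $E_{2,2}$.

In both cases $\pi_1\mathbf M_\rho$ is a quotient of $\mathbb Z/24$ and $\pi_2\mathbf M_\rho$ is a subgroup of $\mathbb Z$. ∎

Let $\mathcal H$ be the monoid of words in the twists $T_v$, $v\in V$, modulo the Hurwitz relations $t\cdot t'=(tt't^{-1})\cdot t$. The pencil defines an element $F\in\mathcal H$. Its letters generate $G$, and their product is the boundary multitwist, which is central.

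If $(S',L')$ is a good pair of the same numerical type, Proposition 3.2 identifies $(P',V')$ with $(P,V)$. Its pencil then gives $F'\in\mathcal H$ with the same properties.

**Proposition 4.3.** *$F^n=F'^n$ in $\mathcal H$ for all sufficiently large $n$.*

*Proof.* We use the stabilization method of Conway–Parker and Auroux [Au2]. Let $\hat G$ be the group with the same presentation as $\mathcal H$. The kernel $Z$ of $\hat G\to G$ is central. By Lemma 4.1, word length identifies $H_1(\hat G)$ with $\mathbb Z$. The exact sequence
$$H_2(G)\to Z\to H_1(\hat G)$$
shows that the length-zero subgroup $Z_0\subset Z$ is a quotient of $H_2(G)$.

Both $F$ and $F'$ have length $c_2+d+4g-4$, so $F^{-1}F'\in Z_0$. We claim that this element is trivial. For $\rho=0$ this follows from Lemma 4.2.

For $\rho>0$, use the central $\mathbb Z$-extension of $\mathrm{Sp}(2g,\mathbb Z)$ defined by Meyer's signature cocycle [Me]. The cocycle is symmetric and conjugation invariant. Hence $t\mapsto(0,t_*)$ defines a homomorphism from $\hat G$ to this extension. It restricts to a homomorphism $\varsigma:Z_0\to\mathbb Z$.

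The composite $H_2(G)\to Z_0\to\mathbb Z$ is evaluation of Meyer's class. This is nonzero, because that class is rationally nonzero on $\mathrm{Mod}(P)$ and $G$ has finite index. Since $Z_0$ is cyclic, $\varsigma$ is injective.

A neighbourhood of an irreducible nodal fibre has signature zero. So by Meyer's theorem and Novikov additivity, $\pm\varsigma(F^{-1}F')$ is the difference of the signatures of the two blown-up pencils. This is zero, which proves the claim.

Now we return to the monoid. Because its product is central, $F$ is central in $\mathcal H$ and is unchanged by cyclic permutation of its letters. Moving the first letter $t$ to the end by Hurwitz moves, and then permuting it back to the front, conjugates every letter by $t$. So $F$ is invariant under simultaneous conjugation by each of its letters, and hence by $G$.

By Lemma 4.1, every generator of $\mathcal H$ therefore divides $F$. Thus the localization $\mathcal H[F^{-1}]$ is a group, and it equals $\hat G$. The equality $F=F'$ in $\hat G$ then means that $F^lF=F^lF'$ in $\mathcal H$ for large $l$. Symmetrically, $F'^lF=F'^lF'$ for large $l$. For $n\ge2l$ we obtain
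$$F^n=F^lF'^{\,n-l}=F'^n.\qquad∎$$

## 5. Proof of Theorem A

Primes denote the corresponding objects on $S'$. All choices in 5.1 and 5.2 are independent of $\mathbf e$.

### 5.1. Charts and Kähler forms

Choose the bases of the pencils so that $f=s_0/s_1$ and $f'$ have all critical values inside the disc $D=\{|\lambda-1|\le\frac14\}$. Let $E$ be the closure of $\mathbb P^1\setminus D$.

Choose a section $s_2$ that is nonzero on $B$. Then $(x,y)=(s_0/s_2,s_1/s_2)$ are coordinates at each base point. Put $R=|(x,y)|$.

Fix an integer $a$ with $K+aL$ and $K'+aL'$ ample. Choose Kähler forms $\kappa,\kappa'$ in these classes that are standard near the base points. To arrange this, replace a local potential $u=O(R^2)$ by $(1-\chi)u+\chi R^2$, where the cutoff $\chi$ varies slowly as a function of $\log R$.

Rescale $s_2$ and $s_2'$ by the same small constant. We may then assume that the charts contain disjoint balls $\{R\le4\}$, on which $\kappa$ and $\kappa'$ both equal $c_0\,\omega_{\rm std}$ for some $c_0>0$.

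Let $S^\circ$ be the complement of the balls $\{R<1\}$. An inequality such as $R\ge3$ is understood to include all points outside the charts.

Put $Y_E=S^\circ\cap f^{-1}(E)$. The identification of fibres in Proposition 3.2 extends to a bundle isomorphism $\iota:Y_E\to Y_E'$ over $E$ that is the identity in the charts.

### 5.2. Three model diffeomorphisms

Fix $n\geq1$ such that Proposition 4.3 holds for $n$ and $n+1$. For $l\in\{n,n+1\}$, let
$$\Pi_l=\{\tfrac12\le|\lambda|\le2,\ -\pi\le\arg\lambda\le(2l-1)\pi\},$$
a rectangle in the universal cover of an annulus. The pullback $Y_l=S^\circ\times_{\mathbb P^1}\Pi_l$ is a Lefschetz fibration over $\Pi_l$ with factorization $F^l$. Trivializing the Hopf bundle over $\Pi_l$ gives coordinates $(b,R,\alpha)\in\Pi_l\times[1,4]\times S^1$ on the collars of its horizontal boundary.

Since $F^l=F'^l$, the classification of Lefschetz fibrations by their monodromy [GS, Ch. 8] gives an orientation-preserving isomorphism $Y_l\to Y_l'$. It covers a diffeomorphism $\varphi$ of $\Pi_l$ supported in the interior. It is $\varphi\times\mathrm{id}$ on the collars, and it identifies holomorphic Morse charts at the critical points.

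The identity component of $\mathrm{Diff}(P,\partial P)$ is contractible. So we can also make the isomorphism agree with $\iota$ over a neighbourhood of $\partial\Pi_l$.

Choose an isotopy $\varphi_R$, supported in the interior of $\Pi_l$, with $\varphi_R=\mathrm{id}$ for $R\le2$ and $\varphi_R=\varphi$ for $R\ge3$. On the collars, replace the isomorphism by
$$(b,R,\alpha)\mapsto(\varphi_R(b),R,\alpha).$$
The resulting diffeomorphism $\Phi_l:Y_l\to Y_l'$ is the identity on $1\le R\le2$.

Let $\Phi:Y\to Y'$ be any of $\Phi_n,\Phi_{n+1},\iota$, and let $h,h'$ be the projections to the base. For $\tau\in[0,1]$ and a 2-form $\gamma$ on the base, set
$$\kappa_\tau=(1-\tau)\kappa+\tau\Phi^*\kappa',\qquad \gamma_\tau=(1-\tau)h^*\gamma+\tau(h'\Phi)^*\gamma .$$
Let $\beta$ be the Fubini–Study form on $\mathbb P^1$ of area one, pulled back to the base.

**Lemma 5.1.** *We have $\gamma_\tau^2=0$. If $\gamma>0$, then $\kappa_\tau\wedge\gamma_\tau\ge0$, with strict inequality off the critical points of $h$. There is $\mu_0$ such that, on all three models,*
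$$\kappa_\tau^2+2\mu\,\kappa_\tau\wedge\beta_\tau>0\qquad\text{for all }\mu\ge\mu_0,\ \tau\in[0,1].$$

*Proof.* Where $\Phi$ preserves fibres, $\gamma_\tau$ is pulled back from the base and $\kappa_\tau$ is positive on the fibres. This gives the first two assertions there.

On the collars, $\gamma_\tau$ is pulled back from the three-dimensional $(b,R)$-space, so $\gamma_\tau^2=0$. Since $\Phi$ preserves $R$ and $\partial_\alpha$, the contraction of $\kappa_\tau$ with $\partial_\alpha$ is $-c_0R\,dR$. Hence, for $\gamma>0$,
$$\kappa_\tau\wedge\gamma_\tau=c_0R\,dR\wedge d\alpha\wedge\big((1-\tau)\gamma+\tau\varphi_R^*\gamma\big)>0.$$

Near the critical points $\Phi$ is holomorphic, so $\kappa_\tau^2>0$ there. The last assertion now follows by compactness, as in the Thurston–Gompf construction. ∎

Apart from finitely many exceptions, every multidegree $\mathbf e$ satisfies
$$M:=\textstyle\prod e_i\ge n^2,\qquad \mu:=|\mathbf e|-a-1\ge\max(\mu_0,0).$$
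Fix such an $\mathbf e$.

### 5.3. A degeneration

In the variables $x,y,w_1,\dots,w_j$, put
$$Q_1=w_1^{e_1}-xG_1,\qquad Q_i=w_i^{e_i}-w_{i-1}y^{e_i-1}-xG_i\quad(i\ge2),$$
where the $G_i$ are general forms of degree $e_i-1$.

These equations define a smooth curve $C\subset\mathbb P^{j+1}$. Off $x=0$ this is Bertini's theorem. On $x=0$ there is just the point $(0:1:0:\dots:0)$, and there the $dQ_i$ are independent.

The map $c=x/y:C\to\mathbb P^1$ has degree $M$ and is totally ramified over $0$. After rescaling $x$ in the $Q_i$, all its other branch values satisfy $|\lambda|>3$. Then $c^{-1}\{\frac12\le|\lambda|\le2\}$ is the connected $M$-fold cover of the annulus. Since $M\ge n^2$, it can be cut into copies of $\Pi_n$ and $\Pi_{n+1}$.

For general constants $a_1,\dots,a_j$, define
$$X_t=\{Q_i(s_0,s_1,w)=t\,a_is_2^{e_i},\quad 1\le i\le j\}\subset \mathrm{Tot}(L^{\oplus j}).$$
Over $S\setminus B$, the surface $X_0$ is the fibre product $(S\setminus B)\times_{\mathbb P^1}C$. This is smooth, because $f$ and $c$ have disjoint sets of critical values. Let $h$ be its projection to $C$.

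Over each chart, use the coordinates $(x,y,w/s_2)\in\mathbb C^{j+2}$. There $X_0$ is the cone over $C$, and $X_t$ is its smoothing $\{Q_i=ta_i\}$. **Over the charts, $X_t$ and $X_t'$ are the same subset of $\mathbb C^{j+2}$.** For small $t\ne0$ they are smooth surfaces of types $S(\mathbf e)$ and $S'(\mathbf e)$.

Define a diffeomorphism
$$\Phi:X_0\cap\{R\ge1\}\longrightarrow X_0'\cap\{R\ge1\}$$
to be $\Phi_n$ or $\Phi_{n+1}$ over the rectangles, and the pullback of $\iota$ over the rest of $C$. It is the identity on $1\le R\le2$.

### 5.4. Comparing the canonical forms

Choose a smooth function $\vartheta(R)$ that is convex and has positive derivative as a function of $\log R$, equals $\log R$ for $R\ge1$, and is affine in $R^2$ near $0$. On $\mathbb C^N$, the form $dd^c\vartheta(|Z|)$ is semipositive, and it is positive near the origin. Elsewhere its kernel is at most the radial complex line. We normalize $dd^c$ so that for $|Z|\geq1$ this form is the pullback of the Fubini–Study form.

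Taking $Z=(x,y)$, and extending by $f^*\beta$, gives a semipositive form $\theta$ on $S$. Taking $Z=(x,y,w/s_2)$, and extending by the pullback of the Fubini–Study form under $(s_0:s_1:w)$, gives a semipositive form $\Theta$ on $\mathrm{Tot}(L^{\oplus j})$. These are curvature forms of $L$ and $p^*L$. Put
$$\Omega=p^*\kappa+\mu\,p^*\theta+\Theta .$$

On $X_t$, for small $t\neq0$, this form represents the canonical class. It is also Kähler. Indeed, a null vector must be vertical for $p$ and radial, which forces $x=y=0$. Such points of $X_t$ are close to the origin, where $\Theta$ is positive. Moreover $\Omega=\Omega'$ over the charts.

On $X_0\cap\{R\ge1\}$ we have $\Omega=p^*\kappa+h^*(\mu c^*\beta+\gamma)$, where $\gamma>0$ is the Fubini–Study form of $C$. By Lemma 5.1,
$$\big((1-\tau)\Omega+\tau\Phi^*\Omega'\big)^2=\big(\kappa_\tau^2+2\mu\,\kappa_\tau\wedge\beta_\tau\big)+2\,\kappa_\tau\wedge\gamma_\tau .$$

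Over the rectangles, the first term is positive and the second is nonnegative. Over the rest of $C$, the first term is the holomorphic pullback of a positive form on $Y_E$, so it is nonnegative. There the second term is positive, because $h$ is a submersion. So the linear path is nondegenerate on the compact set $X_0\cap\{R\ge1\}$.

Now trivialize the smooth families $X_t\cap\{R\ge1\}$ and $X_t'\cap\{R\ge1\}$ for small $t$. On $1\le R\le2$ use the same $R$-preserving trivialization for both. This is possible because $R$ has no critical points there on the cone.

Then $\Phi$ is carried to a diffeomorphism that is the identity on $1\le R\le2$. It extends by the identity to a diffeomorphism $\Phi_t:X_t\to X_t'$.

The linear path from $\Omega$ to $\Phi_t^*\Omega'$ is constant on $R\le2$. For small $t$ it is nondegenerate on $R\ge1$, by openness. Lemma 2.1 completes the proof of Theorem A. ∎

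## 6. Applications

### Proof of Theorem B

Let $S=X(\mathbf d)$ and $L=\mathcal O(1)$. By the Lefschetz theorem, $S$ is simply connected and $L$ is primitive. We have
$$L^2=\prod d_i,\qquad K=kL\ \text{ with }\ k=\sum(d_i-1)-3,\qquad p_1=\Big(3-\sum(d_i^2-1)\Big)L^2 .$$
Since $K^2=p_1+2c_2$, the hypotheses determine $k^2$. They also determine the sign of $k$, because $k<0$ forces $L^2\le4$ and $k>0$ forces $L^2\ge5$. So the numerical types agree, with $\rho=0$.

The multidegrees with $g<10$ are
$$\emptyset,\ (2),\ (3),\ (4),\ (5),\ (2,2),\ (2,3),\ (2,4),\ (2,2,2).$$
They are distinguished by $(L^2,k)$, so we may assume $g\ge10$. Then $(S,L)$ is good by [BS1, Corollary C], applied with last degree $1$.

By definition, $S(\mathbf e)$ is a complete intersection of multidegree $(\mathbf d,\mathbf e)$. So Theorem A gives the first assertion.

For the second, take
$$\mathbf a=(3,7,10,10,10,10,21),\qquad \mathbf b=(2,2,5,5,14,14,15,15).$$
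Both satisfy
$$\prod d_i=4410000,\qquad \sum(d_i-1)=64,\qquad \sum(d_i^2-1)=892.$$
Concatenating $i$ copies of $\mathbf a$ with $N-i$ copies of $\mathbf b$, for $1\le i\le N$, gives $N$ distinct multidegrees with the same invariants. Now append any $\mathbf e$ outside a finite set. ∎

For example, $X(3,7,10,10,10,10,21,m)$ and $X(2,2,5,5,14,14,15,15,m)$ are symplectomorphic for all large $m$. They lie in different irreducible components of the moduli space. Indeed, their small deformations are again complete intersections [Se], and the multidegree can be recovered from the surface. I make no claim about connected components for these examples.

### Hypersurfaces in threefolds

**Corollary 6.1.** *Let $Y,Y'$ be simply connected smooth projective threefolds. Let $L,L'$ be primitive line bundles on them, each a product of seven very ample bundles. Suppose an orientation-preserving homeomorphism $Y\to Y'$ matches the canonical classes and matches $L$ with $L'$. Then smooth members of $|mL|$ and $|mL'|$ are symplectomorphic for all large $m$.*

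*Proof.* A smooth surface $S=\{u=0\}\in|L|$ is simply connected, and $H_2(S)\to H_2(Y)$ is onto. So $(S,L|_S)$ is good. By adjunction, its numerical type is determined by the cohomology ring of $Y$, the classes $K_Y$ and $L$, and the rational class $p_1(Y)$. The last is a homeomorphism invariant.

For general $q\in H^0(Y,mL)$, consider the family $\{u=tw,\ w^m=q\}\subset\mathrm{Tot}(L)$. It is a smooth deformation of $S(m)$, at $t=0$, to members of $|mL|$. Apply Theorem A. ∎

### Non-diffeomorphic surfaces with symplectomorphic covers

The Dolgachev surfaces with fibre multiplicities $(2,7)$ and $(3,4)$ are not diffeomorphic [Fr]. Both have lattice $\langle f,h\rangle\oplus(-E_8)$, with $f^2=0$, $f\cdot h=1$, $h^2=-1$ and $K=5f$.

Choose them with all fibres irreducible. Then $A=h+Nf$ is ample on both for large $N$. For large $N'$, the primitive class $L=N'A+f$ makes both pairs good. By Theorem A, their $m$-fold cyclic covers branched in $|mL|$ are symplectomorphic for all large $m$.

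## 7. Proof of Theorem C

The notation of this section is independent of the preceding ones. It suffices to compare $S_{a,b,c}$ with $S_{a-1,b,c+1}$ for $a\ge3$ and $b,c\ge2$. The last assertion of the theorem then follows from [CW], which finds arbitrarily many deformation types of these simply connected surfaces with the same $b$ and $a+c$.

### 7.1. The monodromy

Put $f_0(y)=\prod_{i=1}^{2b}(y-i)$ and $h_0(y)=f_0(-y)$. Let $\Sigma$ be the curve $z^2=f_0,\ w^2=h_0$, with the involution
$$\Psi(y,z,w)=(-y,w,z).$$
We use the main topological result of [CW]:

> *The mapping class of $\Psi$ lies in the group generated by the Dehn twists about the components of the preimages of the real segments between consecutive branch points.*

The choice of lift of $y\mapsto-y$ is immaterial, since the deck transformations extend over the surfaces below.

Choose general surfaces $N=S_{a-2,b,c-1}$ and $M=S_{2,b,1}$, fibred over lines with coordinates $u$ and $v$, each with fibre $\Sigma$ over $0$. Let $M'=S_{1,b,2}$ be obtained from $M$ by exchanging its two polynomials and replacing $y$ by $-y$. Then $\Psi$ extends to an isomorphism $J:M\to M'$ over the $v$-line.

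The fibration of $N$ has only nodal fibres. Its vanishing cycles are the components of preimages of arcs joining two branch points. All three kinds of collision occur: two roots of $f$, two roots of $h$, and one root of each.

Any loop of pairs $(f_0,h_0)$ with distinct roots lifts to a loop of such surfaces $N$. This is because those surfaces form a Zariski open subset of a vector bundle over the space of pairs. So the set of vanishing cycles is invariant under the lifts of two-coloured braids. These braids act transitively on the arcs of each kind. Hence all the curves in the quoted result are vanishing cycles of $N$.

Some fibres have two nodes. Separate their critical values by adding to the projection a small function that is constant near each critical point. For any given taming form, the fibres stay symplectic if the perturbation is small. The twists about the individual vanishing cycles are now monodromies. We conclude:

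$(*)$ *The surface $\Sigma\subset N$ can be moved through normally framed symplectic surfaces back to itself, with its original framing, by an isotopy inducing $\Psi$.*

Here the framings are pulled back from the $u$-plane.

### 7.2. Two degenerations

Let $\mathcal B\subset\mathbb P^1\times\mathbb P^1\times\Delta$ be the surface $uv=t$, where $\Delta$ is a small disc. Let $o=(0,0,0)$. Let $\mathcal X$ be the bidouble cover of $\mathcal B\times\mathbb P^1$ given by
$$z^2=f_N(u,y)+f_M(v,y)-f_0(y),\qquad w^2=h_N(u,y)+h_M(v,y)-h_0(y).$$
Its fibre over $t=0$ is $N\cup_\Sigma M$. For small $t\ne0$, its fibre $X_t$ is a surface $S_{a,b,c}$. Using $M'$ in place of $M$ gives a family $\mathcal X'$ with fibres $X_t'=S_{a-1,b,c+1}$.

The pullback of $\mathcal O(a+c-4,\,2,\,2b-2)$ from $(\mathbb P^1)^3$ is relatively ample on both families. It restricts to the canonical class for $t\neq0$. Choose Kähler forms $\omega,\omega'$ on $\mathcal X,\mathcal X'$ in this class.

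Near $o$, trivialize $\mathcal X\to\mathcal B$ smoothly as $\Sigma\times U$, with complex horizontal spaces along $\Sigma\times o$. Let $\sigma=\omega|_\Sigma$, and let $\beta$ be the standard form in the coordinates $(u,v)$. Both $\omega$ and $\sigma+\beta$ tame the complex structure near $\Sigma\times o$. Their difference is $d\lambda$ for a 1-form $\lambda=O(|(u,v)|)$.

Cut off $\lambda$ by a slowly varying function of $\log|(u,v)|$. This replaces $\omega$ by a cohomologous taming form that equals $\sigma+\beta$ near $\Sigma\times o$. In the same way, arrange that $\omega'=\sigma'+\beta$ near $\Sigma\times o$.

### 7.3. Matching the components

We claim that there are symplectomorphisms
$$\Phi_N:(N,\omega)\to(N,\omega'),\qquad \Phi_M:(M,\omega)\to(M',\omega')$$
with the following property. In the product charts near $\Sigma$ they equal $\psi_N\times\mathrm{id}$ and $\psi_M\times\mathrm{id}$, where both $\psi_N$ and $\psi_M$ are isotopic to $\Psi$.

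For $N$, first move $\Sigma$ as in $(*)$. Then join $\omega|_N$ linearly to $\omega'|_N$. This is a path of cohomologous taming forms, and $\Sigma$ is symplectic for all of them.

Moser's theorem and symplectic isotopy extension [Au1, Proposition 4] give a symplectomorphism $(N,\omega)\to(N,\omega')$ that preserves $\Sigma$. It induces a map $\psi_N$ isotopic to $\Psi$, and it preserves the normal framing up to homotopy. By uniqueness of framed symplectic tubular neighbourhoods [Go, Lemma 2.1], we can make it equal to $\psi_N\times\mathrm{id}$ near $\Sigma$.

For $M$, apply the same argument to $\omega|_M$ and $J^*\omega'$, without moving $\Sigma$, and then compose with $J$. This proves the claim.

The maps $\psi_N,\psi_M:(\Sigma,\sigma)\to(\Sigma,\sigma')$ are isotopic and area-preserving. By Moser's theorem they are joined by a path $\psi_s$ of area-preserving maps.

### 7.4. Gluing

Choose $\delta>0$ so that all the product descriptions hold for $|u|,|v|\le2\delta$. For small $t\ne0$, the surface $X_t$ consists of the two regions $\{|u|\ge\delta\}$ and $\{|v|\ge\delta\}$ and a neck $\Sigma\times A_t$, where
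$$A_t=\{uv=t,\ |u|,|v|\le\delta\}.$$
The same holds for $X_t'$.

Identify the two outer regions with the corresponding parts of the central fibre, by diffeomorphisms tending to the identity as $t\to0$. On the collars $\delta\le|u|\le2\delta$ and $\delta\le|v|\le2\delta$, use the coordinate projections.

On these regions, define $\Phi_t:X_t\to X_t'$ by $\Phi_N$ and $\Phi_M$. There $\Phi_t^*\omega'-\omega\to0$ uniformly as $t\to0$. So the linear path between the two forms is nondegenerate there for small $t$.

On the neck, put
$$\Phi_t(q,\zeta)=(\psi_{s(\zeta)}(q),\zeta),$$
where $s:A_t\to[0,1]$ is constant near each end and makes the map match $\Phi_N$ and $\Phi_M$. Then
$$\Phi_t^*\omega'=\sigma+\beta+ds\wedge\alpha,$$
where $\alpha$ is a 1-form in the $\Sigma$ directions. For dimension reasons, $\sigma\wedge\alpha=0$ and $\beta\wedge ds=0$. Hence
$$(\sigma+\beta+\tau\,ds\wedge\alpha)^2=2\,\sigma\wedge\beta>0\qquad(0\le\tau\le1).$$

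The linear path from $\omega$ to $\Phi_t^*\omega'$ is therefore nondegenerate on all of $X_t$. Both forms are canonical, so Lemma 2.1 proves Theorem C. ∎
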